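\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Smoothness of the discontinuity set]{Smoothness of the discontinuity set in optimal transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the discontinuity set of the optimal transport map onto an arbitrary smooth domain is a smooth hypersurface near $\HH^{n-1}$-almost all of its points, and that the map is smooth up to this hypersurface from both sides.
\end{abstract}
\maketitle

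\section{Introduction}

Partial regularity for the Monge-Amp\`ere equation of optimal transport between non-convex domains is due to Figalli and Kim \cite{FK}. Let $\Omega,\Omega^*\subset\R^n$, $n\ge2$, be bounded open sets carrying densities of equal mass,
\begin{equation}\label{dens}
f\in C^\infty(\Omega),\quad g\in C^\infty(\overline{\Omega^*}),\qquad 0<\lambda\le f,g\le\Lambda .
\end{equation}
By Brenier's theorem \cite{B}, the optimal map for the quadratic cost is the gradient of a convex function $u:\R^n\to\R$ such that
\begin{equation}\label{push}
(\nabla u)_\#(f\chi_\Omega\,dx)=g\chi_{\Omega^*}\,dy .
\end{equation}
In this setting their result reads:

\begin{thm}[Partial regularity]\label{FK}
The set of points $x\in\Omega$ with $\p u(x)\cap\Omega^*\ne\emptyset$ is open and has full measure. In this set $u$ is smooth, strictly convex, and solves
$$\det D^2u=f/g(\nabla u).$$
\end{thm}

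The complement of this set in $\Omega$ is the singular set $\Sigma$. It contains the discontinuity set of the map,
$$J:=\{x\in\Omega:\ u\mbox{ is not differentiable at }x\}.$$
Caffarelli \cite{C2} showed that $\Sigma$ is empty when $\Omega^*$ is convex, and that otherwise $J$ may contain a hypersurface. In that case $J$ is an unknown boundary, which is sent to two different parts of $\p\Omega^*$.

Here we establish the regularity of this free boundary, and of $u$ up to it, in all dimensions and without any convexity.

\begin{thm}[Smoothness of the discontinuity set]\label{main}
Assume \eqref{dens}, \eqref{push} and $\p\Omega^*\in C^\infty$. Then $\HH^{n-1}$-almost every $x_0\in J$ has a neighborhood $U$ with the following properties.

a) $\Sigma\cap U=J\cap U$ is a $C^\infty$ hypersurface which divides $U$ into two open sets $U^\pm$.

b) The restriction of $u$ to $U^\pm$ is $C^\infty$ up to $J\cap U$, with positive definite Hessian. Its gradient is a diffeomorphism from $U^\pm\cup(J\cap U)$ onto a relatively open subset of $\overline{\Omega^*}$.

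c) For $x\in J\cap U$, the set $\p u(x)$ is a segment. It meets $\overline{\Omega^*}$ only at its end points, where it is transversal to $\p\Omega^*$.
\end{thm}

\begin{rem}
By $\p\Omega^*\in C^\infty$ we mean that $\Omega^*=\{\rho>0\}$, with $\rho$ smooth and $\nabla\rho\neq0$ on $\{\rho=0\}$. The target may be disconnected, its curvatures may change sign or vanish to infinite order, and $\Omega$ is an arbitrary bounded open set.
\end{rem}

Suppose that $\Omega^*=\Omega_1^*\cup\Omega_2^*$, where the two open sets have disjoint closures. The interface between the two regions of $\Omega$ which supply them is
$$\mathcal F:=\{x\in\Omega:\ \p u(x)\mbox{ meets both }\overline{\Omega_1^*}\mbox{ and }\overline{\Omega_2^*}\}.$$
It is closed in $\Omega$ and contained in $J$. By c), it coincides with $J$ near each of its points at which Theorem \ref{main} applies. This gives

\begin{cor}\label{cor}
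Under the hypotheses of Theorem \ref{main}, $\mathcal F$ is a $C^\infty$ hypersurface outside a relatively closed set of $\HH^{n-1}$-measure zero.
\end{cor}

Convexity of $u$ alone implies that $J$ is covered by countably many graphs of differences of convex functions \cite{Z}, see also Kitagawa and McCann \cite{KM}. The planar case was studied by Yu \cite{Y} and Figalli \cite{F1}, and further results and examples can be found in \cite{MR}, \cite{RS}. The results closest to ours concern two classes of targets. Chen and Liu \cite{CL} proved regularity of $\mathcal F$ when $\Omega_1^*$ and $\Omega_2^*$ are convex. For polyhedral targets, Chen, Li, Li, Liu and Wu \cite{CW1} showed that $\overline J\cap\Omega$ is smooth outside a set of dimension $n-2$, extending the planar result of \cite{CLL}. In \cite{CW2} the same authors obtained the bound $\dim_{\HH}\Sigma\le n-1$ without convexity of the domains. Theorem \ref{main} gives no information on the points of $\Sigma$ where $u$ is differentiable, and we do not prove that they form an $\HH^{n-1}$-null set.

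The proof starts from the approach to boundary regularity in Savin's papers \cite{S1}, \cite{S2}, where quadratic separation on the boundary controls the shape of the sections. In our problem neither the boundary nor the data on it are prescribed, and we use a form of quadratic separation which holds automatically almost everywhere. Let
$$v(y):=\sup_{x\in\Omega}\,(x\cdot y-u(x)),$$
and fix a ball $B_R\supset\overline{\Omega^*}$. We call $x\in J$ a \emph{point of quadratic separation} if $\p u(x)$ is a segment $[y^-,y^+]$, the \emph{chord} of $x$, and for some $\kappa>0$
\begin{equation}\label{qs}
v(y)-v(y^+)-x\cdot(y-y^+)\ge\kappa\dist(y,\mathcal L)^2\qquad\forall y\in B_R,
\end{equation}
where $\mathcal L$ is the line containing the chord. Theorem \ref{main} is the combination of the next two statements, in which the hypotheses are the same.

\begin{thm}[Transversality]\label{trans}
$\HH^{n-1}$-almost every $x\in J$ is a point of quadratic separation whose chord is transversal to $\p\Omega^*$ at both end points.
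\end{thm}

\begin{thm}[Regularity at transversal points]\label{reg}
Let $x_0\in J$ be a point of quadratic separation whose chord is transversal to $\p\Omega^*$ at both end points. Then a), b), c) hold in a neighborhood of $x_0$.
\end{thm}

Transversality is the obliqueness of the boundary condition on $J$. The proofs of obliqueness in \cite{C3}, \cite{U}, \cite{CLW}, \cite{CL} rely on convexity of the target. We argue differently, and compare the chords of points of $J$ which are displaced along the normal to $\p\Omega^*$. The equation enters only through Theorem \ref{FK} and a bound on the degeneracy of $u$ (Lemma \ref{power}). We prove this bound by a concavity maximum principle in the spirit of Korevaar \cite{K}. For Theorem \ref{reg} we adapt known methods: Pogorelov's estimate in tangential directions as in \cite{C3}, \cite{CLW}, even reflection as in \cite{CF}, \cite{CLW}, and the iteration of \cite{C1}.

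\section{Quadratic separation}

We write $x=(x_1,x')$ and denote by $\mu_w$ the Monge-Amp\`ere measure of a convex function $w$. We redefine $u$ outside $\Omega$ so that it is the Legendre transform of $v$. Then
$$G(x,y):=u(x)+v(y)-x\cdot y\ge0$$
vanishes exactly when $y\in\p u(x)$, or equivalently $x\in\p v(y)$. The left side of \eqref{qs} is $G(x,y)$, and
\begin{equation}\label{sym}
G(x,\tilde y)+G(\tilde x,y)=(x-\tilde x)\cdot(y-\tilde y)\qquad\mbox{if }y\in\p u(x),\ \tilde y\in\p u(\tilde x).
\end{equation}
From \eqref{push} we have, for Borel sets $E\subset\Omega$ and $E^*\subset\R^n$,
\begin{equation}\label{mass}
\int_Ef=\int_{\p u(E)\cap\Omega^*}g,\qquad\int_{E^*\cap\Omega^*}g=\int_{\p v(E^*)\cap\Omega}f.
\end{equation}
Hence $\mu_u\ge\lambda/\Lambda$ in $\Omega$, and in any open set on which $\p v\subset\Omega$,
\begin{equation}\label{eqv}
\mu_v=F\chi_{\Omega^*}\,dy,\qquad F:=g/f(\nabla v).
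\end{equation}
For $x\in\Omega$ the extreme points of $\p u(x)$ lie in $\overline{\Omega^*}$. If $x\in J$, then $\p u(x)$ misses $\Omega^*$ by Theorem \ref{FK}, so its extreme points lie on $\p\Omega^*$.

Besides Alexandrov's maximum principle and the interior estimates for the Monge-Amp\`ere equation (see \cite{F2}), we use two standard consequences of the comparison principle. Let $S$ be a bounded convex domain. If $\mu_w\ge c$ in $S$ and the oscillation of $w$ in $S$ is at most $h$, then
\begin{equation}\label{vol}
|S|\le Ch^{n/2}.
\end{equation}
If $w_1,w_2\in C(\overline S)$ are convex and agree on $\p S$, then
\begin{equation}\label{stab}
|w_1-w_2|\le C(n)\diam S\,\big(|\mu_{w_1}-\mu_{w_2}|(S)\big)^{1/n}.
\end{equation}

\begin{lem}\label{ae}
$\HH^{n-1}$-almost every $x\in J$ is a point of quadratic separation.
\end{lem}

\begin{proof}
It suffices to consider, for fixed rationals $a<b$, the points $x\in J$ such that $a$ and $b$ are interior to the range of $y_1$ on $\p u(x)$. Let
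\begin{equation}\label{PLT}
U_a(z):=\inf_t\,(u(t,z)-at),\qquad z\in\R^{n-1}.
\end{equation}
This function is convex, and finite on the projection of $\Omega$. At the points under consideration $U_a(x')=u(x)-ax_1$, and the same holds for $b$. So these points lie on the locally Lipschitz graph $x_1=(U_a-U_b)(x')/(b-a)$. By Alexandrov's theorem we may assume that $U_a$ is twice differentiable at $x'$. Since $v(a,\cdot)$ is the Legendre transform of $U_a$,
$$G(x,(a,y'))=U_a(x')+v(a,y')-x'\cdot y'\ge c\,|y'-\nabla U_a(x')|^2$$
for bounded $y'$. In particular $\p u(x)$ meets $\{y_1=a\}$ in a single point, hence it is a segment $[y^-,y^+]$. Given $y\in B_R$, there is $\theta\in[c,1]$ such that one of the points $\theta y+(1-\theta)y^\pm$ lies on $\{y_1=a\}$. Now \eqref{qs} follows from the convexity of $G(x,\cdot)$.
\end{proof}

In the next two lemmas $x$ is a point of quadratic separation. In their proofs we translate, rotate and subtract an affine function so that
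$$x=0,\quad y^+=0,\quad u,v\ge0,\quad u(0)=0,\quad\{v=0\}=[-L,0]\,e_1 .$$
Since $\p u(\Omega)\subset B_R$, the inequality \eqref{qs} then gives
\begin{equation}\label{up}
u(0,\xi')\le C|\xi'|^2\qquad\mbox{for small }\xi'.
\end{equation}

\begin{lem}\label{strict}
We have $\p v(y^\pm)=\{x\}$.
\end{lem}

\begin{proof}
Suppose that $u(\bar x)=0$ for some $\bar x\ne0$. We may assume that $\bar x$ lies in a ball $B\subset\Omega$ centered at $0$. The convex set $\{u\le h\}\cap B$ contains $\bar x$, and by \eqref{up} it contains the disc $\{0\}\times B'_{c\sqrt h}$. Since $u(te_1)=o(t)$ as $t\to0^+$, it also contains a point $t_he_1$ with $t_h/h\to\infty$. So its volume is at least $ch^{(n-1)/2}$ if $\bar x_1\neq0$, and at least $c\,t_hh^{(n-2)/2}$ if $\bar x_1=0$. Both bounds contradict \eqref{vol}. The argument for $y^-$ is the same.
\end{proof}

Thus \eqref{eqv} holds near $y^\pm$, and $F$ is continuous at these points. We now make the lemma quantitative, using that $\chi_{\Omega^*}$ is locally monotone in the inward directions.

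\begin{lem}\label{power}
There are an integer $K$ depending only on $n$, and $c=c(x)>0$, such that
$$G(\tilde x,y)\ge c\,|\tilde x-x|^K\qquad\mbox{for all }\tilde x\in\R^n,\ y\in\p u(x).$$
\end{lem}

\begin{proof}
Since $G(\tilde x,\cdot)$ is affine on the chord, we may take $y=y^+=0$. The vectors $e$ which point strictly into $\Omega^*$ at $0$ and are not parallel to $e_1$ span $\R^n$. As $u$ is convex and is finite only on a bounded set, it suffices to show $u(\tilde x)\ge c|\tilde x\cdot e|^K$ for each such $e$ and small $\tilde x$. After a linear change of variables $e=e_n$, and in this proof we write $y=(\bar y,t)\in\R^{n-1}\times\R$. For a small $r$ let
$$W(\bar y,s):=\min_{|t|\le r}\,(v(\bar y,t)-st),\qquad\phi(s):=-W(0,s).$$
Then $u(\tilde x)\ge\phi(\tilde x_n)$, and we need to show $\phi(s)\ge c|s|^K$ for small $s$. The function $\phi$ is convex and $\phi(0)=\phi'(0)=0$. By Lemma \ref{strict}, $\phi(s)>0$ for $s\neq0$.

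We choose $r$ so that in $B_{4r}$ the equation \eqref{eqv} holds, $\sup F\le2\inf F$, and $\chi_{\Omega^*}$ is nondecreasing in $t$. Mollifying $F\chi_{\Omega^*}$ and adding a small constant, we find smooth functions $F_j>0$ in $\overline B_{2r}$ with $F_j\to F\chi_{\Omega^*}$ in $L^1$ and
\begin{equation}\label{mon}
F_j(\bar y,t')\ge\tfrac12F_j(\bar y,t)\qquad\mbox{for }t'\ge t.
\end{equation}
By \cite{CNS} and \eqref{stab} there are smooth convex solutions of $\det D^2v_j=F_j$ in $B_{2r}$ which converge uniformly to $v$. Let $W_j$ be the corresponding transforms. Since $v(0,\pm r)>0$, there is $s_1\in(0,1)$ such that for $|s|\le2s_1$, small $\bar y$ and large $j$, the minimum defining $W_j$ is attained at an interior point $t=-\p_sW_j$. There $W_j$ is smooth and
\begin{equation}\label{eqW}
m:=-\p_s^2W_j>0,\qquad A:=D^2_{\bar y}W_j>0,\qquad\det A=F_j(\bar y,t)\,m .
\end{equation}

For $s\in[0,s_1]$, $\theta\in[\frac14,\frac34]$ and a small parameter $\sigma$, set
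$$\Delta_j:=W_j(\bar y,\sigma+\theta s)-\theta W_j(\bar y,\sigma+s)-(1-\theta)W_j(\bar y,\sigma)\ge0.$$
Since $\phi$ is not affine on $[0,s_1]$, there are $r_1,c_1>0$ such that $\Delta_j\ge c_1$ when $s=s_1$, $|\bar y|\le r_1$, $|\sigma|\le r_1$ and $j$ is large. The function $W(\cdot,0)$ is nonnegative and vanishes only on $[-L,0]e_1$. So there are $\beta,\tau>0$ with $W(\bar y,0)-\beta y_1\ge3\tau$ on $\{|\bar y|=r_1\}$. For $|\sigma|$ small and $j$ large, the function
$$\eta(\bar y):=\tau+\beta y_1-W_j(\bar y,\sigma)$$
is negative on $\{|\bar y|=r_1\}$, and $\eta(0)\ge\tau/2$. We claim that for $|\bar y|\le r_1$
\begin{equation}\label{claim}
\Delta_j\ge\omega:=\delta\,s^K\cos\big(2\pi(\theta-\tfrac12)\big)\,\eta(\bar y),
\end{equation}
where $\delta\le1/4$ is fixed so that $\delta\sup\eta<c_1$.

Otherwise $\Delta_j-\omega$ has a negative minimum in $(\bar y,s,\theta)$. At this point $\omega>0$ and $s<s_1$, so the minimum is interior. We use the superscripts $-,0,+$ for quantities evaluated at $\sigma$, $\sigma+\theta s$, $\sigma+s$. The second derivatives in $\theta$, in $s$ and in $\bar y$ give
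$$s^2m^0\le4\pi^2\omega,\qquad s^2m^+\ge K(K-1)\,\omega,\qquad A^0\ge\theta A^++(1-\theta-\delta)A^-\ge\tfrac14A^+.$$
Since $t^+\ge t^0$, the last inequality together with \eqref{mon} and \eqref{eqW} yields $m^0\ge4^{-n}m^+$. This contradicts the first two if $K(K-1)>4^{n+1}\pi^2$, and \eqref{claim} is proved.

Taking $\bar y=0$, $\theta=1/2$ and $j\to\infty$, we obtain
$$\phi(\sigma)+\phi(\sigma+s)-2\phi(\sigma+s/2)\ge cs^K.$$
The choices $\sigma=0$ and $\sigma=-s$ give $\phi(\pm s)\ge cs^K$.
\end{proof}

\section{Proof of Theorem \ref{trans}}

By Lemma \ref{ae} we only need to show that the points of quadratic separation whose chord is tangent to $\p\Omega^*$ at an end point form an $\HH^{n-1}$-null set. We label this end point $y^+$, and let $k\in[2,\infty]$ be the order to which $\rho$ vanishes at $y^+$ along the chord.

Assume that the set has positive measure. By a countable decomposition and Lusin's theorem, it contains a compact set $E$ of positive measure on which \eqref{qs} and Lemma \ref{power} hold with fixed constants, $y^\pm$ are continuous, and either $k>K$, or $k$ is a constant in $[2,K]$. We restrict $E$ to a small neighborhood of a point in the support of $\HH^{n-1}|_E$, and choose coordinates in which $y^+=0$ and $y^-=-2Le_1$ at that point. Thus
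$$|y^+|+|y^-+2Le_1|\le\eps\qquad\mbox{on }E,$$
with $\eps$ as small as we wish. The constants $c$, $C$ in this section do not depend on $\eps$.

As in Lemma \ref{ae}, $E$ is a Lipschitz graph over a compact set $E'\subset\R^{n-1}$, and $|E'|>0$. For $z\in E'$ we write the line containing the chord as $\{(a,Y(a,z)):a\in\R\}$, with $Y$ affine in $a$, and we let $\tau(z)$ be the first coordinate of $y^+$. We set
$$\varphi(a,z):=\rho(a,Y(a,z)),\qquad b(a,z):=\nabla'\rho(a,Y(a,z)).$$
By tangency, $|b|\ge c$ for $a$ near $0$. For $z,\tilde z\in E'$ we abbreviate
$$\delta Y(a):=Y(a,\tilde z)-Y(a,z),\qquad\Gamma_a:=(\tilde z-z)\cdot\delta Y(a),\qquad\Gamma:=\Gamma_{-L/2},$$
and we measure the distance between the two lines by
$$d(z,\tilde z):=|\delta Y(-L)|+|\delta Y(-L/2)|.$$
Let $\underline\tau=\min\{\tau(z),\tau(\tilde z)\}$. From \eqref{sym}, \eqref{qs} and Lemma \ref{power},
\begin{equation}\label{G1}
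\Gamma_a\ge c\,|\delta Y(a)|^2+c\,|\tilde z-z|^K\qquad\mbox{for }-L\le a\le\underline\tau .
\end{equation}
Since $\Gamma_a$ is affine in $a$ and nonnegative on this interval, we deduce
\begin{equation}\label{G2}
d\le C|\tilde z-z|,\qquad cd^2\le\Gamma_{-L}+\Gamma\le C\Gamma,\qquad\Gamma_a\ge c(\underline\tau-a)\Gamma\quad\mbox{for }-\tfrac L2\le a\le\underline\tau .
\end{equation}
In particular $Y$ and $b$ are Lipschitz in $z$, and $d>0$ if $z\ne\tilde z$. Taylor's formula and \eqref{G1} give
\begin{equation}\label{G3}
|b(a,z)\cdot\delta Y(a)|\le|\varphi(a,z)|+|\varphi(a,\tilde z)|+C\Gamma_a\qquad\mbox{for }-L\le a\le\underline\tau .
\end{equation}

We reach a contradiction separately for $k>K$, for $3\le k\le K$, and for $k=2$.

\begin{lem}
The case $k>K$ is impossible.
\end{lem}

\begin{proof}
For small $\ell>0$ and $a\in\ell\mathbb Z$, let $E_a=\{z\in E':a\le\tau(z)<a+\ell\}$. On $E_a$ we have $|\varphi(a,z)|\le C\ell^{K+1}$. Suppose that $z,\tilde z\in E_a$ satisfy
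$$z+s\,b(a,z)=\tilde z+\tilde s\,b(a,\tilde z),\qquad|s|,|\tilde s|\le s_0,$$
where $s_0$ is a small constant. Using \eqref{G3} at $z$ and at $\tilde z$, we find $\Gamma_a\le Cs_0(\ell^{K+1}+\Gamma_a)$. By \eqref{G1}, $|\tilde z-z|\le C\ell^{1+1/K}$, and therefore $|\tilde s-s|\le C\ell^{1+1/K}$.

Thus at least $c\,\ell^{-1-1/K}$ of the uniformly bi-Lipschitz maps $z\mapsto z+s\,b(a,z)$ send $E_a$ to mutually disjoint subsets of a fixed ball. Hence $|E_a|\le C\ell^{1+1/K}$. Summing in $a$ gives $|E'|\le C\ell^{1/K}$, and we let $\ell\to0$.
\end{proof}

From now on $k$ is a constant in $[2,K]$. We have $\p_a^{k-1}\varphi(\tau(z),z)=0$, and $|\p_a^k\varphi|\ge c$ for $|a|\le\eps$. Therefore
\begin{equation}\label{tau}
|\tau(z)-\tau(\tilde z)|\le C_1\,d(z,\tilde z).
\end{equation}
So for small $\ell\geq0$ the vector fields
$$b_\ell(z):=b(\tau(z)-\ell,z)$$
are uniformly Lipschitz on $E'$, and $|b_\ell-b_0|\le C\ell$. We extend $b_0$ to a bounded Lipschitz field on $\R^{n-1}$ and set $T_s(z)=z+sb_0(z)$. As $s\to0$ these maps are uniformly bi-Lipschitz and converge to the identity. Hence, for each $i$ and each bounded measurable set $Z$,
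\begin{equation}\label{stein}
|\{z\in Z:\ T_s^i(z)\notin Z\}|\to0\qquad\mbox{as }s\to0.
\end{equation}

\begin{lem}
The case $3\le k\le K$ is impossible.
\end{lem}

\begin{proof}
We first show that for $z,\tilde z\in E'$ and small $s,\ell>0$,
\begin{equation}\label{pair}
\tilde z=z+sb_\ell(z),\quad d(z,\tilde z)\le\frac{\ell}{2C_1}\qquad\Longrightarrow\qquad d(z,\tilde z)^2\le Cs\ell^2.
\end{equation}
Let $a=\tau(z)-\ell$. By \eqref{tau}, both $\tau(z)-a$ and $\tau(\tilde z)-a$ lie in $[\ell/2,2\ell]$, so $|\varphi(a,z)|+|\varphi(a,\tilde z)|\le C\ell^3$. Then \eqref{G3} gives $\Gamma_a\le Cs(\ell^3+\Gamma_a)$, while $\Gamma_a\ge c\ell d^2$ by \eqref{G2}. This proves \eqref{pair}.

Let $\eps_0=\eps_0(n)$ be small. By Egorov's theorem there are $r_0>0$ and $Z\subset E'$ of positive measure such that
$$|B_r(z)\setminus E'|\le\eps_0|B_r|\qquad\mbox{for }z\in Z,\ r\le r_0.$$
By \eqref{stein}, for each small $s$ there is $z\in Z$ with $\tilde z=T_s(z)\in Z$. Put
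$$d=d(z,\tilde z)\in(0,Cs],\qquad\ell=4C_1d,\qquad r=\sqrt s\,d.$$
The map $\zeta\mapsto\zeta+sb_\ell(\zeta)$ is bi-Lipschitz on $E'$ with constants close to $1$. It sends $z$ within $Cs\ell\le r$ of $\tilde z$, so it sends $E'\cap B_r(z)$ into $B_{3r}(\tilde z)$. By the choice of $Z$, there is $\zeta\in E'\cap B_r(z)$ whose image $\tilde\zeta$ belongs to $E'$. By the first inequality in \eqref{G2},
$$|d(\zeta,\tilde\zeta)-d|\le Cr\le d/2 .$$
Now \eqref{pair} applied to $\zeta,\tilde\zeta$ gives $d^2\le Csd^2$, which is false for small $s$.
\end{proof}

\begin{lem}
The case $k=2$ is impossible.
\end{lem}

\begin{proof}
Since the chords miss $\Omega^*$, we have $q:=-\rho_{11}(0)>0$. Fix a large integer $m$ and let $s>0$ be small depending on $m$ and $\eps$. Suppose that the points
\begin{equation}\label{chain}
z_i=T_s^i(z_0),\qquad i=0,\dots,2m,
\end{equation}
all belong to $E'$. Let $X_i\in E$ be the corresponding points and $P_i$ their end points $y^+$. We set
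$$\tau_i=\tau(z_i),\qquad\nu_i=\nabla\rho(P_i),\qquad\omega_i=(1,\p_aY(a,z_i)).$$
Then $\nu_i\cdot\omega_i=0$ and $b_0(z_i)=\nu_i'$, which gives
\begin{equation}\label{slope}
b_0(z_i)\cdot(Y(a,z_j)-Y(a,z_i))=\nu_i\cdot(P_j-P_i)+(a-\tau_j)\,\nu_i\cdot\omega_j .
\end{equation}
Since $\rho(P_i)=\rho(P_j)=0$ and $\nu_i\cdot\omega_j=(\nu_i-\nu_j)\cdot\omega_j$, we have
\begin{equation}\label{tay}
\begin{split}
\nu_i\cdot(P_j-P_i)&=-\tfrac12D^2\rho(0)[P_j-P_i,P_j-P_i]+O(\eps)|P_j-P_i|^2,\\
\nu_i\cdot\omega_j&=-D^2\rho(0)[P_j-P_i,e_1]+O(\eps)|P_j-P_i| .
\end{split}
\end{equation}

\smallskip
{\it Step 1: the end points move backwards along the chords.} Consider the pair $z_i,z_{i+1}$, for which $\Gamma_a$ is $s$ times the expression \eqref{slope}. At $a=\underline\tau$ we obtain $\Gamma_a\le Cs|P_{i+1}-P_i|^2$. By \eqref{G1}, $|\delta Y(\underline\tau)|\le C\sqrt s\,|P_{i+1}-P_i|$, hence
$$P_{i+1}-P_i=(\tau_{i+1}-\tau_i)(e_1+O(\eps)).$$
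At $a=-L/2$ we now find
\begin{equation}\label{Gi}
0<\Gamma=s\,(\tfrac12Lq+O(\eps))(\tau_i-\tau_{i+1}).
\end{equation}
So $\beta_i:=\tau_0-\tau_i$ is increasing in $i$, and $P_j-P_i=(\beta_i-\beta_j)(e_1+O(\eps))$ for all $i,j$. Then \eqref{tay} becomes
\begin{equation}\label{tay2}
\nu_i\cdot(P_j-P_i)=(\tfrac12q+O(\eps))(\beta_i-\beta_j)^2,\qquad\nu_i\cdot\omega_j=(q+O(\eps))(\beta_i-\beta_j).
\end{equation}

\smallskip
{\it Step 2: we show that $\beta_m\le Cm^{-1/2}\beta_{2m}$.} We can write
$$X_{i+1}-X_i=s\nu_i+t_ie_1,\qquad t_i=(X_{i+1}-X_i)\cdot\omega_i .$$
On $[-L,-L/2]$ the function $a\mapsto G(X_{i+1},(a,Y(a,z_i)))$ is affine with slope $-t_i$, and by \eqref{sym} it lies between $0$ and $\Gamma_a\le C\Gamma$. Thus $|t_i|\le Cs(\beta_{i+1}-\beta_i)$ by \eqref{Gi}. The convexity of $u$ and \eqref{tay2} give
\begin{align*}
0\le G(X_{2m},P_0)&\le\sum_{i<2m}(X_{i+1}-X_i)\cdot(P_{i+1}-P_0)\\
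&\le s\sum_{i<2m}\Big(q(\beta_{i+1}-\beta_i)^2-\frac q4\beta_i^2+C(\beta_{i+1}-\beta_i)\beta_{2m}\Big).
\end{align*}
Therefore $m\beta_m^2\le\sum_{i<2m}\beta_i^2\le C\beta_{2m}^2$.

\smallskip
{\it Step 3: conclusion.} With $U=U_{-L/2}$ as in \eqref{PLT} and $Y(z)=Y(-L/2,z)$, let
$$D(z,\zeta):=U(\zeta)-U(z)-Y(z)\cdot(\zeta-z)=\inf_tG\big((t,\zeta),(-L/2,Y(z))\big).$$
By Lemma \ref{power} and \eqref{up}, for $z\in E'$ and $\zeta$ near $z$,
\begin{equation}\label{D}
c|\zeta-z|^K\le D(z,\zeta)\le C|\zeta-z|^2 .
\end{equation}
The function $\psi(z,t):=D(z,z+tb_0(z))$ is increasing in $t>0$. We compare it with $\beta_i$. Write
$$z_i=z_0+is\,b_0(z_0)+\xi_i,\qquad Q_i=Y(z_i)-Y(z_0).$$
Then $|\xi_i|\le Cis\beta_i$ and $|Q_i|\le Cis$. Also $c\beta_i\le b_0(z_0)\cdot Q_i\le C\beta_i$ by \eqref{slope} and \eqref{tay2}. We use the identity
$$D(z_0,\zeta)=D(z_0,z_i)+D(z_i,\zeta)+Q_i\cdot(\zeta-z_i),\qquad0\le D(z_0,z_i)\le Q_i\cdot(z_i-z_0),$$
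at $\zeta=z_0+is\,b_0(z_0)$ and at $\zeta=z_0+2is\,b_0(z_0)$. Since $ms$ is small, it gives
$$\psi(z_0,is)\le Cis\beta_i,\qquad\psi(z_0,2is)\ge c\,is\beta_i .$$
By Step 2, and for a suitable fixed $m$,
$$\psi(z_0,ms)\le Cm^{-1/2}\psi(z_0,4ms)\le4^{-2K-1}\psi(z_0,4ms).$$
By \eqref{stein}, for all small $s$ the chain \eqref{chain} lies in $E'$ for at least half of the points $z_0\in E'$. Hence
$$\int_{E'}\log\frac{\psi(z,4t)}{\psi(z,t)}\,dz\ge(K+\tfrac12)\,|E'|\log4\qquad\mbox{for all small }t.$$
Summing over $t=4^{-j}$, we contradict the lower bound $\psi(z,t)\ge ct^K$ from \eqref{D}.
\end{proof}

The three lemmas show that $E$ cannot exist, and Theorem \ref{trans} is proved.

\section{Proof of Theorem \ref{reg}}

The chord of $x_0$ misses $\Omega^*$ and is transversal at $y^+$. So after an affine change in $y$, the dual change in $x$, and the subtraction of an affine function, we have
\begin{equation}\label{adapt}
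\begin{gathered}
x_0=0,\quad y^+=0,\quad y^-=-e_1,\quad u(0)=v(0)=0,\\
\Omega^*=\{y_1>\gamma(y')\}\mbox{ near }0,\qquad|\gamma(y')|\le C|y'|^2 .
\end{gathered}
\end{equation}
We say that these coordinates are \emph{adapted} to $y^+$. The problem \eqref{push} keeps its form. Every statement about $y^+$ below has a counterpart for $y^-$ in its own adapted coordinates. We first determine the shape of the sections of $v$ at $y^+$.

\begin{lem}\label{shape}
For every $\eps>0$ there is a neighborhood of $0$ in which
$$v(y)\le|y|^{2-\eps},\qquad\mbox{and}\qquad v(y)\ge|y|^{2+\eps}\quad\mbox{if }y\in\overline{\Omega^*}.$$
\end{lem}

\begin{proof}
For small $h$ let $p$ be a point of $\{v\le h\}$ at which $y_1$ is maximal, and set $\ell=p_1$. Then $\ell\to0$ as $h\to0$, and $\ell/h\to\infty$ by Lemma \ref{strict}. Consider the convex set
$$S:=\Big\{v<h+\frac h{2\ell}\,y_1\Big\},$$
which contains $0$ and $p$. Since $v\ge0$, and $v\ge hy_1/\ell$ for $y_1\ge\ell$, we have $|y_1|<2\ell$ and $v<2h$ in $S$. By \eqref{qs} we also have $|y'|\le C\sqrt h$ in $S$. Thus $S\cap\p\Omega^*\subset\{|y_1|\le Ch\}$.

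The set $S\cap\{y_1>\ell/4\}$ lies in $\Omega^*$ and contains the dilation of $S$ by the factor $1/4$ about $p$. So \eqref{vol} gives $|S|\le Ch^{n/2}$. The reverse bound $|S|\ge ch^{n/2}$ follows from $\mu_v\le C$ and Alexandrov's maximum principle.

We normalize $S$ by a linear map which preserves the half space $\{y_1>0\}$, so that its image $\tilde S$ lies between two concentric balls of radii $1$ and $n$. Let $\tilde v$ be the function $h^{-1}v-1-y_1/(2\ell)$ in the new coordinates. Then $\tilde v=0$ on $\p\tilde S$ and $\tilde v(0)=-1$. By \eqref{eqv},
$$|\mu_{\tilde v}-c_h\chi_{\{y_1>0\}}|(\tilde S)=o(1)\qquad\mbox{as }h\to0,$$
for some constants $c\le c_h\le C$. Let $w$ solve $\mu_w=c_h\chi_{\{y_1>0\}}$ in $\tilde S$, with $w=0$ on $\p\tilde S$. By \eqref{stab}, $|w-\tilde v|=o(1)$. By Alexandrov's maximum principle, $B_c\subset\{w<-1/2\}$ and $|\nabla w|\le C$ in $\{w<-1/4\}$.

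For a smooth solution of $\det D^2w=\phi>0$ with $\p_e\phi=0$, Pogorelov's estimate bounds $|w+1/4|\,w_{ee}$ in $\{w<-1/4\}$ in terms of $n$ and $\sup|w_e|$ only (see \cite{C3}). By approximation it applies to our $w$, and gives $w_{ee}\le C$ in $B_c$ for all unit vectors $e\perp e_1$. Since $v\ge0$, this means that for small $\theta$ and $h\le h(\theta)$,
$$v(0,y')<h\qquad\Longrightarrow\qquad v(0,\theta y')<C\theta^2h,$$
with $C$ independent of $\theta$. Given $\eps'>0$, we fix $\theta$ small and iterate. We obtain for all small $h$
$$v(0,y')\le h\qquad\mbox{if }|y'|\le\tau:=h^{1/2+\eps'}.$$

Now $c\ell\tau^{n-1}\le|S|\le C\ell h^{(n-1)/2}$ implies $c\sqrt h\le\ell\le h^{1/2-n\eps'}$. So the part of $\{v\le h\}\cap\overline{\Omega^*}$ near $0$ lies in the ball of radius $Ch^{1/2-n\eps'}$. On the other hand, $\{v\le h\}$ contains the convex hull of $\{0\}\times B'_\tau$, $p$ and $-e_1$, and hence it contains $B_{c\tau}$. The lemma follows since $\eps'$ is arbitrary.
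\end{proof}

\begin{lem}\label{touch}
The chord of $x_0$ meets $\overline{\Omega^*}$ only at $y^\pm$.
\end{lem}

\begin{proof}
Suppose that $\bar y\in\overline{\Omega^*}$ is an interior point of the chord, and let $\tau=h^{1/2+\eps}$. By Lemma \ref{shape} at both end points, $0\le v\le h$ on the convex hull of the balls $B_\tau(y^\pm)$. So each $x\in\p v(B_{\tau/2}(\bar y))$ satisfies $|x_1|\le Ch$ and $|x'|\le Ch/\tau$. From \eqref{mass},
$$c\tau^n\le|\Omega^*\cap B_{\tau/2}(\bar y)|\le Ch\,(h/\tau)^{n-1},$$
which is false if $\eps$ and then $h$ are chosen small.
\end{proof}

For a small $r_0$ we define the two branches
$$u^\pm(x):=\max\big\{x\cdot y-v(y):\ y\in\overline{\Omega^*},\ |y-y^\pm|\le r_0\big\}.$$
By Lemma \ref{touch}, the maximizers tend to $y^\pm$ as $x\to x_0$, and the extreme points of $\p u(x)$ approach $\{y^+,y^-\}$. Therefore, in a neighborhood of $x_0$,
$$u=\max\{u^+,u^-\},$$
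and $\CC:=\{u^+=u^-\}\subset J$ is a Lipschitz graph which separates the sets $U^\pm:=\{u^\pm>u^\mp\}$.

If $y\in\p u^+(x)\cap\Omega^*$, then $y$ is an interior maximizer. So $y\in\p u(x)$, and $x\in U^+$ by Theorem \ref{FK}. Thus, for Borel sets $E$ near $x_0$,
\begin{equation}\label{branch}
\p u^+(E)\cap\Omega^*=\p u(E\cap U^+)\cap\Omega^* .
\end{equation}
By duality, Lemma \ref{shape} shows that for each $\eps'>0$ and all small $x$,
\begin{equation}\label{dual}
u^+\le|x|^{2-\eps'},\qquad u^-+x_1\le|x|^{2-\eps'},\qquad u^+\ge|x|^{2+\eps'}\quad\mbox{if }x_1\ge0 .
\end{equation}
For the last bound we test with multiples of $x/|x|+e_1$.

At each $x\in\CC$ we choose maximizers $y^\pm(x)$. They lie on $\p\Omega^*$, and they define adapted coordinates \eqref{adapt} centered at $x$. We choose these coordinates so that they converge to the ones at $x_0$ as $x\to x_0$. In them $u^+\ge0$ and $u^-+x_1\ge0$. We write $c_0=f(0)/g(0)$ and $\pi(x)=(\max\{x_1,0\},x')$.

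\begin{lem}[Reflection]\label{refl}
In adapted coordinates at a point of $\CC$, assume that
$$u^+\le Mr^2,\qquad u^-+x_1\le Mr^2\qquad\mbox{in }B_{4r},$$
where $M\ge1$ and $Mr$ is small. Then there is a convex function $\bar u$ in $B_r$, even in $x_1$, such that
$$|u^+-\bar u\circ\pi|\le CM^2r^3\quad\mbox{in }B_r,\qquad|\mu_{\bar u}-c_0\,dx|(B_r)\le C(Mr)^{n+1}.$$
\end{lem}

\begin{proof}
In $B_{3r}$ the subgradients of $u^+$ lie in $\{|y|\le Mr,\ y_1\ge-\sigma\}$, where $\sigma=C(Mr)^2$. Those which are not in $\Omega^*$ lie in the slab
$$Z:=\{|y'|\le Mr,\ |y_1|\le\sigma\},\qquad|Z|\le C(Mr)^{n+1}.$$
The hypothesis also shows that $\CC\cap B_{4r}\subset\{|x_1|\le Mr^2\}$. Let $\tau=2Mr^2$ and
$$\bar u(x):=u^+(|x_1|-\tau,x')+\sigma|x_1| .$$
This function is convex since $\p_1u^+\ge-\sigma$. By \eqref{branch}, $\p u^+\subset Z$ in $\{x_1\le-\tau\}$. Together with $|\nabla u^+|\le Mr$ this gives the first estimate, and it shows that $\mu_{\bar u}(\{x_1=0\})\le2|Z|$.

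Off this hyperplane, $\mu_{\bar u}$ is obtained from $\mu_{u^+}$ by translation and reflection. By \eqref{mass}, \eqref{branch} and the Lipschitz continuity of $f$ and $g$,
$$|\mu_{u^+}-c_0\chi_{U^+}dx|(B_{2r})\le|Z|+CMr^{n+1}.$$
In $B_{2r}$ the sets $U^+$ and $\{x_1>-\tau\}$ differ by a set of measure at most $CMr^{n+1}$, and the second estimate follows.
\end{proof}

\begin{lem}\label{expan}
There are $\alpha,c,C>0$ with the following property. In adapted coordinates at any point of $\CC$ near $x_0$, there is a matrix $A$ with $cI\le A\le CI$ and $Ae_1\parallel e_1$, such that
$$\big|u^+(x)-\tfrac12A\,\pi(x)\cdot\pi(x)\big|\le C|x|^{2+\alpha}\qquad\mbox{in }B_c.$$
\end{lem}

\begin{proof}
Let $N=\mathrm{diag}(N_1,N')$ be a block diagonal matrix with $N_1>0$ and $c_0(\det N)^2=1$. We say that $u^+$ is \emph{$(\eta,h,N)$-flat} if
$$\big|h^{-1}u^+(\sqrt hN\xi)-\tfrac12|\pi(\xi)|^2\big|\le\eta\qquad\mbox{for }\xi\in B_2,$$
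and similarly for $u^-$ in its own adapted coordinates. Below $\eps>0$ is a small constant depending only on $n$.

\smallskip
{\it Step 1: flatness at one scale.} We work at $x_0$. For small $h$ let $M=h^{-\eps}$ and $r=M\sqrt h$. By \eqref{dual}, Lemma \ref{refl} applies, and $S:=\{\bar u<h\}$ lies between the balls of radii $\sqrt{h/M}$ and $\sqrt{hM}$. Let $w$ solve $\det D^2w=c_0$ in $S$, with $w=h$ on $\p S$. It is even in $x_1$, and by \eqref{stab}
$$|w-\bar u|\le M^{C(n)}h^{1+1/(2n)}=o(h).$$
In particular $w\ge-o(h)$ and $w(0)=o(h)$. Let $N=D^2w(0)^{-1/2}$. By the interior estimates, the function $h^{-1}w(\sqrt hN\xi)$ is defined in a domain between $B_c$ and $B_C$, and has bounded third derivatives in $B_{c/2}$. Its value and its gradient at $0$ are therefore $o(1)$. So for each small $\vartheta$, $u^+$ is $(C\vartheta+o(1),\vartheta^2h,N)$-flat, and $\|N\|,\|N^{-1}\|\le C\sqrt M$. The same holds for $u^-$.

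For $x\in\CC$ let
$$\omega(t):=\max_\pm\ \sup_{|\xi|\le t}\big(u^\pm(x+\xi)-u(x)-y^\pm(x)\cdot\xi\big).$$
By the above and \eqref{dual}, given $\eta_0>0$, the following holds at $x_0$ for all small $h_0$ and $M:=h_0^{-\eps}$:
\begin{equation}\label{start}
\begin{gathered}
u^\pm\mbox{ are }(\eta_0,h_0,N_0^\pm)\mbox{-flat},\qquad\|N_0^\pm\|,\|(N_0^\pm)^{-1}\|\le M/4,\\
\omega(M^2\sqrt{h_0})\le M^5h_0 .
\end{gathered}
\end{equation}
We may take these inequalities to be strict. Then, for fixed $h_0$, they hold at all points of $\CC$ near $x_0$, after multiplying $N_0^\pm$ by factors close to $1$.

\smallskip
{\it Step 2: iteration.} Let $\alpha=1/(4n)$, $h_j=\theta^{2j}h_0$ and $\eta_j=\theta^{\alpha j}\eta_0$, where $\theta$, $\eta_0$, $h_0$ are chosen small in this order. At a point where \eqref{start} holds, we prove by induction that
$$u^\pm\mbox{ are }(\eta_j,h_j,N_j^\pm)\mbox{-flat},\qquad\|(N^\pm_{j-1})^{-1}N_j^\pm-I\|\le C\eta_{j-1}.$$
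Suppose that this holds up to the index $j$. Then the matrices and their inverses have norm at most $M/2$. So $\omega(c\sqrt{h_i}/M)\le3h_i$ for $i\le j$, and together with \eqref{start} this gives
$$\omega(t)\le M^8t^2\qquad\mbox{for }\sqrt{h_j}\le t\le M^2\sqrt{h_0}.$$
Thus Lemma \ref{refl} applies with $r=M\sqrt{h_j}$ and with $M^9$ in place of $M$. Let $\tilde u(\xi)=h_j^{-1}\bar u(\sqrt{h_j}N_j^+\xi)$. After this rescaling both errors in the lemma are at most $M^{C(n)}\sqrt{h_j}\le h_j^{1/4}$ in $B_2$.

Let $w$ solve $\det D^2w=1$ in $B_1$, with $w=\tilde u$ on $\p B_1$. By \eqref{stab}, the comparison principle and the interior estimates,
$$|w-\tilde u|\le Ch_j^{1/(4n)},\qquad\big\|w-\tfrac12|\xi|^2\big\|_{C^3(B_{1/2})}\le C\eta_j .$$
Since $u^+\ge0$ and $u^+(0)=0$, we get $|w(0)|+|\nabla w(0)|\le Ch_j^{1/(8n)}$. Since $w$ is even in $\xi_1$, the matrix $N_{j+1}^+:=N_j^+D^2w(0)^{-1/2}$ is block diagonal. By Taylor's formula $u^+$ is $(\eta,h_{j+1},N_{j+1}^+)$-flat, with
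$$\eta\le C\theta\eta_j+C\theta^{-2}h_j^{1/(8n)}\le\eta_{j+1}.$$
The same argument applies to $u^-$, and the induction is complete. The matrices $N_j^+$ converge geometrically to a limit $N$, and the lemma holds with $A=(NN^T)^{-1}$.
\end{proof}

{\it End of proof of Theorem \ref{reg}.}

By Lemma \ref{expan} for both branches, $\CC$ separates at most quadratically from a hyperplane at each of its points, and this hyperplane is orthogonal to $y^+(x)-y^-(x)$. Hence $\CC$ is a $C^{1,1}$ hypersurface. At each of its points we have, in adapted coordinates,
\begin{equation}\label{bdry}
|u(x)-\tfrac12Ax\cdot x|\le C|x|^{2+\alpha}\qquad\mbox{for }x\in U^+ .
\end{equation}

Let $z\in U^+$ be at distance $d$ from $\CC$, and use \eqref{bdry} at the nearest point. In $B_{cd}(z)$ the subgradients of $u$ are within $o(d)$ of $Ax$, and $(Ax)_1\ge cd$. So they belong to $\Omega^*$, and $u$ is a smooth solution in this ball by Theorem \ref{FK}. In particular $\Sigma=J=\CC$ near $x_0$. We rescale the ball to unit size. Caffarelli's interior $C^{1,\alpha}$ and $C^{2,\alpha}$ estimates (see \cite{C1}, \cite{F2}), followed by the Schauder estimate for the difference $u-\frac12Ax\cdot x$, give
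$$|D^2u-A|\le Cd^\alpha,\qquad[D^2u]_{C^\alpha}\le C\qquad\mbox{in }B_{cd/2}(z),$$
possibly with a smaller $\alpha$. Together with \eqref{bdry}, this shows that $u$ is $C^{2,\alpha}$ in $U^+$ up to $\CC$, with $D^2u>0$. The same holds in $U^-$. By the inverse function theorem, the gradient maps $U^\pm\cup\CC$ diffeomorphically onto a neighborhood of $y^\pm$ in $\overline{\Omega^*}$. Property c) follows by continuity from Lemma \ref{touch} and the transversality at $x_0$.

It remains to prove higher regularity. Assume that $u$ is $C^{m,\alpha}$ up to $\CC$ on both sides, for some $m\ge2$. Let $\Phi$ be the difference of $C^{m,\alpha}$ extensions of $u|_{U^+}$ and $u|_{U^-}$. Then $\CC=\{\Phi=0\}$ and $\nabla\Phi=y^+(x)-y^-(x)$ on $\CC$. Near $y^\pm$ the function $v$ is $C^{m,\alpha}$ in $\overline{\Omega^*}$, and
$$\det D^2v=g/f(\nabla v)\quad\mbox{in }\Omega^*,\qquad\Phi(\nabla v)=0\quad\mbox{on }\p\Omega^* .$$
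The equation is uniformly elliptic, the boundary is smooth, and the boundary condition is oblique by transversality. We flatten $\p\Omega^*$ and apply the Schauder estimates for the oblique derivative problem \cite[Section 6.7]{GT} to tangential difference quotients. This gives $v\in C^{m+1,\alpha}$ up to $\p\Omega^*$. Hence $u$ is $C^{m+1,\alpha}$ up to $\CC$ on both sides, and $\CC$ is a $C^{m+1,\alpha}$ hypersurface. Properties a) and b) follow by induction on $m$. \qed

\begin{thebibliography}{9999}

\bibitem[B]{B} Brenier Y., Polar factorization and monotone rearrangement of vector-valued functions, {\it Comm. Pure Appl. Math.} {\bf 44} (1991), 375-417.

\bibitem[C1]{C1} Caffarelli L., Interior $W^{2,p}$ estimates for solutions of the Monge-Amp\`ere equation, {\it Ann. of Math.} {\bf 131} (1990), 135-150.

\bibitem[C2]{C2} Caffarelli L., The regularity of mappings with a convex potential, {\it J. Amer. Math. Soc.} {\bf 5} (1992), 99-104.

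\bibitem[C3]{C3} Caffarelli L., Boundary regularity of maps with convex potentials II, {\it Ann. of Math.} {\bf 144} (1996), 453-496.

\bibitem[CNS]{CNS} Caffarelli L., Nirenberg L., Spruck J., The Dirichlet problem for nonlinear second-order elliptic equations I, {\it Comm. Pure Appl. Math.} {\bf 37} (1984), 369-402.

\bibitem[CF]{CF} Chen S., Figalli A., Boundary $\eps$-regularity in optimal transportation, {\it Adv. Math.} {\bf 273} (2015), 540-567.

\bibitem[CL]{CL} Chen S., Liu J., Regularity of singular set in optimal transportation, {\it Invent. Math.}, arXiv:2210.13841.

\bibitem[CLL]{CLL} Chen S., Li Y., Liu J., Optimal (partial) transport to non-convex polygonal domains, Preprint arXiv:2311.15655.

\bibitem[CLW]{CLW} Chen S., Liu J., Wang X.-J., Global regularity for the Monge-Amp\`ere equation with natural boundary condition, {\it Ann. of Math.} {\bf 194} (2021), 745-793.

\bibitem[CW1]{CW1} Chen S., Li Q.-R., Li Y., Liu J., Wu X., Optimal transport to non-convex polyhedral domains, Preprint arXiv:2610.18756.

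\bibitem[CW2]{CW2} Chen S., Li Q.-R., Li Y., Liu J., Wu X., Hausdorff dimension of the singular set in optimal transport, Preprint arXiv:2610.28228.

\bibitem[F1]{F1} Figalli A., Regularity properties of optimal maps between nonconvex domains in the plane, {\it Comm. Partial Differential Equations} {\bf 35} (2010), 465-479.

\bibitem[F2]{F2} Figalli A., {\it The Monge-Amp\`ere equation and its applications}, European Mathematical Society, Z\"urich, 2017.

\bibitem[FK]{FK} Figalli A., Kim Y.-H., Partial regularity of Brenier solutions of the Monge-Amp\`ere equation, {\it Discrete Contin. Dyn. Syst.} {\bf 28} (2010), 559-565.

\bibitem[GT]{GT} Gilbarg D., Trudinger N., {\it Elliptic partial differential equations of second order}, Springer, Berlin, 2001.

\bibitem[KM]{KM} Kitagawa J., McCann R., Free discontinuities in optimal transport, {\it Arch. Ration. Mech. Anal.} {\bf 232} (2019), 1505-1541.

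\bibitem[K]{K} Korevaar N., Convex solutions to nonlinear elliptic and parabolic boundary value problems, {\it Indiana Univ. Math. J.} {\bf 32} (1983), 603-614.

\bibitem[MR]{MR} McCann R., Rakshit A., Discontinuities in optimal transport between nonconvex domains, Preprint arXiv:2611.03950.

\bibitem[RS]{RS} Rakshit A., Sen A., On the planar optimal transport problem, Preprint arXiv:2611.28490.

\bibitem[S1]{S1} Savin O., Global $W^{2,p}$ estimates for the Monge-Amp\`ere equation, {\it Proc. Amer. Math. Soc.} {\bf 141} (2013), 3573-3578.

\bibitem[S2]{S2} Savin O., Pointwise $C^{2,\alpha}$ estimates at the boundary for the Monge-Amp\`ere equation, {\it J. Amer. Math. Soc.} {\bf 26} (2013), 63-99.

\bibitem[U]{U} Urbas J., On the second boundary value problem for equations of Monge-Amp\`ere type, {\it J. Reine Angew. Math.} {\bf 487} (1997), 115-124.

\bibitem[Y]{Y} Yu Y., Singular set of a convex potential in two dimensions, {\it Comm. Partial Differential Equations} {\bf 32} (2007), 1883-1894.

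\bibitem[Z]{Z} Zaj\'\i\v cek L., On the differentiation of convex functions in finite and infinite dimensional spaces, {\it Czechoslovak Math. J.} {\bf 29} (1979), 340-348.

\end{thebibliography}
\end{document}
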